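\documentclass[reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[A $t^{2/3}$ bound for a random walk driven by exclusion]{A $t^{2/3}$ bound for a critical random walk driven by totally asymmetric exclusion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an upper bound with the KPZ exponent for a one-dimensional random walk driven by the totally asymmetric simple exclusion process, in the critical case where the walk travels at the characteristic speed. For all local monotone jump rates with drift less than one in absolute value, there is a density at which the walk has this speed and stays within $t^{2/3+o(1)}$ of the characteristic. The proof relates the fluctuation exponent to the H\"older exponent of the speed as a function of the density, and selects the density by minimizing an integral of the speed. For symmetric exclusion, the same relation shows that the critical walk has fluctuation exponent at most $1/2$ if and only if its speed vanishes to second order.
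\end{abstract}

\maketitle

\section{Introduction}

We prove that a random walk driven by the totally asymmetric simple exclusion process (TASEP) has a critical density at which its fluctuations are at most $t^{2/3+o(1)}$. Density fluctuations of an exclusion process travel at a characteristic speed, and we call a density \emph{critical} if the walk has that same speed. At a critical density the walk never leaves behind the part of the environment that it has explored, and the usual renewal arguments fail.

In the standard model the walk jumps at rate $\lambda_1$ from a particle and at rate $\lambda_0$ from a hole, going to the right with probability $p_1$ and $p_0$ respectively. Most work concerns the symmetric simple exclusion process (SSEP), whose characteristic speed is zero. Limit theorems for very fast and very slow environments are proved in \cite{hs}. In \cite{hkt} the law of large numbers is proved for all but at most two densities, together with Gaussian fluctuations when the speed is not zero. By \cite{ckr} the speed is strictly monotone in the density, and that paper lists any bound on the critical fluctuations as an open problem. Menezes, Peterson and Xie \cite{mpx} treat the case $p_0=p_1=1/2$, where the walk is a martingale, and compute its limiting variance. They also ask for the scale of the fluctuations when $\lambda_0=\lambda_1$, $p_0=1-p_1$ and the density is $1/2$. The predictions for this case disagree. The weakly coupled limit of \cite{jm} suggests $t^{3/4}$, whereas \cite{huveneers} predicts diffusive fluctuations and a quadratic response to a small force, up to logarithms. Lower bounds for symmetric walks in some other environments are proved in \cite{bhkt}.

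Less is known when the environment has a drift. A law of large numbers on asymmetric exclusion is proved in \cite{abhs} for walks with a large drift. In \cite{cp} it is proved on independent drifted walks, at all densities except the critical one. In physics, a walk on the TASEP is called a passive slider on a growing surface. When the walk is faster on holes than on particles (the case called advection), renormalization arguments and simulations give critical fluctuations of order $t^{2/3}$ \cite{dk,nmb}. This is also the order for the second class particle \cite{bs}.

Here we prove the upper bound with this exponent, for arbitrary local monotone rates with drift less than one. In the standard model this covers $\lambda_0=\lambda_1\le 1$ and all $0<p_1\le p_0<1$. To our knowledge, it is the first upper bound with an explicit exponent at a critical density that needs neither a small parameter nor exact solvability of the walk.

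The proof has two ideas. The first is a bootstrap that turns a modulus of continuity for the speed into a bound on the fluctuations. For the TASEP, a Lipschitz bound gives the exponent $2/3$. The second idea supplies this Lipschitz bound without any estimate on the walk. The speed and the characteristic speed both decrease with the density. Where the speed crosses the characteristic speed from below, it is therefore squeezed between a constant and a line.

The result falls short of a full solution in three ways. The critical density is not explicit. We obtain the matching lower bound only if the speed is not flat at that density (Corollary \ref{c1}). Finally, the question of \cite{mpx} for the SSEP remains open: we only reduce the diffusive upper bound to a statement about the speed (Corollary \ref{c2}).

Several tools come from earlier work. The comparison with independent blocks at a slightly different density follows \cite{ckr,cp}. Sprinkled decoupling was proved for the SSEP in \cite{bt}, whose coupling we use, and for Hammersley's process in \cite{pv}. For the TASEP we derive it from the variational formula of \cite{sep}, with backward paths as in \cite{bf} and the crossing argument of \cite{catpim}. The change of measure in Section \ref{s:converse} is of the kind used in \cite{bs}.

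\section{Model and statement of the theorem}

For $\rho\in(0,1)$ let $\mu_\rho$ be the Bernoulli product measure of density $\rho$ on $\{0,1\}^{\ZZ}$. Write $(\theta_k\eta)_x=\eta_{x+k}$, and let $\eta^{y,y+1}$ be $\eta$ with the sites $y$ and $y+1$ exchanged. Fix local functions $r_+,r_-:\{0,1\}^{\ZZ}\to[0,\infty)$ such that
\begin{equation}\label{mono}
r_+\text{ is nonincreasing and } r_- \text{ is nondecreasing.}
\end{equation}
The environment and the walk have the joint generator
\begin{equation}
\begin{aligned}
L^{\mathrm{joint}}f(\eta,x)&=\sum_{y\in\ZZ}q_y(\eta)\left[f(\eta^{y,y+1},x)-f(\eta,x)\right]\\
&\quad+\sum_{\pm}r_\pm(\theta_x\eta)\left[f(\eta,x\pm1)-f(\eta,x)\right].
\end{aligned}
\end{equation}
We consider two environments, with characteristic speed $c(\rho)$ and dynamic exponent $z$:
\[
\begin{array}{llll}
\text{TASEP:}& q_y(\eta)=\eta_y(1-\eta_{y+1}),& c(\rho)=1-2\rho,& z=3/2,\\
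\text{SSEP:}& q_y(\eta)=1,& c(\rho)=0,& z=2.
\end{array}
\]
Let $\PP_\rho$ be the law of $(\eta(t),X_t)_{t\ge0}$ with $\eta(0)\sim\mu_\rho$ and $X_0=0$. Let $v_\circ$ and $v_\bullet$ be the values of $r_+-r_-$ on the empty and on the full configuration. By \eqref{mono}, $v_\bullet\le r_+-r_-\le v_\circ$.

Events indexed by a large parameter $t$ hold \emph{with high probability} (w.h.p.) if, for every $D$, they fail with probability at most $t^{-D}$ once $t$ is large enough. When densities are allowed to vary, this is required uniformly over densities in any compact subset of $(0,1)$.

Our main theorem is the following.

\begin{theorem}\label{t1}
Let the environment be the TASEP, and assume $v_\circ<1$ and $v_\bullet>-1$. There is $\rho_*\in(0,1)$ such that, for every $\eps>0$, under $\PP_{\rho_*}$,
\begin{equation}
\sup_{s\le t}\left|X_s-(1-2\rho_*)s\right|\le t^{2/3+\eps}\qquad\text{w.h.p.}
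\end{equation}
In particular, this bound holds almost surely for all large $t$, and so also under the quenched law for almost every environment. Moreover $\EE_{\rho_*}|X_t-(1-2\rho_*)t|^p\le t^{2p/3+o(1)}$ for every $p\geq 1$.
\end{theorem}

We deduce it from two further theorems. Put
\[
m_t(\rho)=\EE_\rho X_t,\qquad v_t(\rho)=m_t(\rho)/t,\qquad v(\rho)=\limsup_{t\to\infty}v_t(\rho).
\]
These functions are nonincreasing in $\rho$. By Lemma \ref{l:speed} below, the $\limsup$ is a limit wherever $v$ is continuous. Define the fluctuation exponent and the H\"older exponent
\begin{align}
\chi(\rho)&=\inf\{a\ge0:\ |X_t-c(\rho)t|\le t^a\text{ w.h.p. under }\PP_\rho\},\\
\kappa(\rho)&=\sup\{k\ge0:\ \sup\nolimits_{\rho'\ne\rho}|\rho'-\rho|^{-k}\,|v(\rho')-c(\rho)|<\infty\}.
\end{align}
Equivalently, $\chi(\rho)$ is the least $a\ge0$ with $\EE_\rho|X_t-c(\rho)t|^p\le t^{ap+o(1)}$ for all $p\ge1$.

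\begin{theorem}\label{t2}
For both environments and every $\rho_*\in(0,1)$:
\begin{enumerate}[\upshape(i)]
\item $\chi(\rho_*)\le\max\left\{\frac12,\,1-\frac{\kappa(\rho_*)}{2z}\right\}$;
\item if $\chi(\rho_*)\le 1/z$, then $\kappa(\rho_*)\ge 2z(1-\chi(\rho_*))$.
\end{enumerate}
\end{theorem}

The next theorem identifies the density in Theorem \ref{t1}.

\begin{theorem}\label{t3}
Let the environment be the TASEP and set
\[
W(\rho)=\int_0^\rho\left(v(u)-c(u)\right)\dd u .
\]
If $\rho_*\in(0,1)$ is a local minimum of $W$, then for all $\rho$ near $\rho_*$,
\begin{equation}\label{lip}
|v(\rho)-c(\rho_*)|\le4|\rho-\rho_*|.
\end{equation}
If $v_\circ<1$ and $v_\bullet>-1$, such a minimum exists.
\end{theorem}

Together these theorems say when the exponent $2/3$ is attained.

\begin{corollary}\label{c1}
For the TASEP, at every local minimum $\rho_*\in(0,1)$ of $W$ we have $\kappa(\rho_*)\ge1$ and
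\[
\max\{\chi(\rho_*),\tfrac12\}=\max\{1-\tfrac13\kappa(\rho_*),\tfrac12\}.
\]
Thus $\chi(\rho_*)=2/3$ unless $v-c(\rho_*)$ vanishes at $\rho_*$ to an order strictly larger than one. In particular, $\chi=2/3$ on every open interval on which $v=c$.
\end{corollary}

For the SSEP, exchanging particles and holes reverses the monotonicity in \eqref{mono}. Hence Theorem \ref{t2} applies to the standard model whenever $\lambda_0=\lambda_1$, and it gives the following.

\begin{corollary}\label{c2}
Consider the standard model on the SSEP with $\lambda_0=\lambda_1$ and $p_0=1-p_1$. Then $\chi(1/2)\le1/2$ if and only if $|v(1/2+\eps)|\le|\eps|^{2-o(1)}$ as $\eps\to0$. If $|v(1/2+\eps)|\le C|\eps|^{1+\delta}$ for some $\delta>0$, then $\chi(1/2)<3/4$.
\end{corollary}

\section{Proofs}

The proofs use two facts about the environment, both proved in Section \ref{s:tech}. First, two independent equilibria whose densities differ by slightly more than $s^{-1/(2z)}$ can be coupled so that they are ordered after time $s$ (Lemma \ref{l:sprinkle}). Second, the environment near a characteristic up to time $\tau$ depends only on an initial interval of length about $\tau^{1/z}$ (Lemma \ref{l:local}).

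We construct all walks from the same randomness. Let $\Lambda\ge1$ be an upper bound for $r_\pm$. Each site carries two Poisson processes of rate $\Lambda$, labelled $+$ and $-$, and each point has an independent mark $U$, uniform on $[0,\Lambda]$. A walk that is at $x$ when a $\pm$ point occurs there jumps to $x\pm1$ if $U\le r_\pm(\theta_x\eta(t))$. We record three consequences.

\emph{Order.} Let $X$ and $Y$ be driven by $\eta$ and $\eta'$. Suppose that $\eta'\le\eta$ at all sites within the range of $r_\pm$ from $X$. Then the inequality $X\le Y$ is preserved. Indeed, walks at different sites jump one at a time, and for walks at the same site we use \eqref{mono}. This also shows that $m_t$ is nonincreasing.

\emph{Poisson bound.} The number of jumps in time $t$ is dominated by a Poisson variable of mean $2\Lambda t$. In particular $|X_t|\le3\Lambda t$ w.h.p. By the Cauchy--Schwarz inequality, the complement of a high probability event contributes $o(1)$ to the moments of positions at polynomially large times. Also, if $a>\chi(\rho)$, a union bound over integer times gives
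\begin{equation}\label{sup}
\sup_{s\le t}|X_s-c(\rho)s|\le t^a\qquad\text{w.h.p. under }\PP_\rho.
\end{equation}

\emph{Restarting.} Suppose a bound on the displacement over a given time holds w.h.p. By stationarity, translation invariance and a union bound, it holds w.h.p. for the walks started from polynomially many given space-time points. By the Poisson bound, it then holds for the increments of $X$ starting from polynomially many given times of polynomial size.

\subsection{Comparison with independent blocks}

\begin{lemma}\label{l:block}
Fix $\gamma,K>0$, and let $s$ be the large parameter. Let $\tau\ge s$, $\ell=s+\tau$, $n\in\NN$ and $\Delta\in\ZZ$ satisfy $n\ell\le s^K$ and $|\Delta|\le s^K$.
\begin{enumerate}[\upshape(a)]
\item Suppose that $\rho'\le\rho-s^{-1/(2z)+\gamma}$ and that $X_s\le\Delta$ w.h.p. under $\PP_\rho$. Then the walk at density $\rho$ can be coupled with i.i.d.\ variables $Z_1,\dots,Z_n$, distributed as $X_\tau$ under $\PP_{\rho'}$, so that
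\[
X_{n\ell}\le n\Delta+Z_1+\dots+Z_n\qquad\text{w.h.p.}
\]
Consequently $m_{n\ell}(\rho)\le n\Delta+n\,m_\tau(\rho')+1$ for large $s$.
\item Suppose that $\rho'\ge\rho+s^{-1/(2z)+\gamma}$ and that $X_s\ge\Delta$ w.h.p. under $\PP_\rho$. Then the reverse inequalities hold, with $-1$ in place of $+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We prove (a); the proof of (b) is the same. Construct the process one block at a time, and let $\mathcal F_k$ contain everything constructed up to time $k\ell$. Sample $\eta^k(k\ell)\sim\mu_{\rho'}$ independently of $\mathcal F_k$. During $[k\ell,(k+1)\ell]$, run $\eta^k$ and $\eta$ with the coupling of Lemma \ref{l:sprinkle}. The resulting $\eta$ is a stationary exclusion process of density $\rho$.

At time $k\ell+s$, start a walk $Y^k$ driven by $\eta^k$ from the site $X_{k\ell}+\Delta$. Let $Z_{k+1}$ be its displacement up to time $(k+1)\ell$. Given $\mathcal F_k$, the process $\eta^k$ is stationary of density $\rho'$ and the starting point of $Y^k$ is deterministic. So $Z_{k+1}$ is independent of $\mathcal F_k$ and has the required law. It is $\mathcal F_{k+1}$-measurable, so the $Z_k$ are i.i.d.

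With high probability the following hold for all $k<n$:
\begin{itemize}
\item $X$ stays in $[-s^{K+1},s^{K+1}]$ up to time $n\ell$;
\item $\eta^k\le\eta$ on $[-s^{K+2},s^{K+2}]$ during $[k\ell+s,(k+1)\ell]$, by Lemma \ref{l:sprinkle};
\item $X_{k\ell+s}\le X_{k\ell}+\Delta$, by restarting.
\end{itemize}
On this event the order $X\le Y^k$ is preserved, so $X_{(k+1)\ell}\le X_{k\ell}+\Delta+Z_{k+1}$. Sum over $k$. The bound on the mean follows from the Poisson bound.
\end{proof}

A crude choice of $\Delta$ already compares the mean at a finite time with the speed.

\begin{lemma}\label{l:speed}
Uniformly for $\rho$ in compact subsets of $(0,1)$, and for all large $\tau$,
\begin{equation}\label{sandwich}
v(\rho+2\tau^{-1/10})-C\tau^{-1/2}\le v_\tau(\rho)\le v(\rho-2\tau^{-1/10})+C\tau^{-1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $T\in[\tau^2,\tau^4]$. Apply Lemma \ref{l:block}(a) with $s=\tau^{1/2}$, $\Delta=\lceil3\Lambda s\rceil$, $n=\lfloor T/\ell\rfloor$ and $\rho'=\rho-s^{-1/5}$. This is allowed because $1/(2z)\ge1/4$. Since $|m_T-m_{n\ell}|\le\Lambda\ell$ and $|v_\tau|\le\Lambda$, we get
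\[
v_T(\rho)\le v_\tau(\rho-\tau^{-1/10})+C\tau^{-1/2}.
\]
Iterate this along the times $\tau^{2^j}$. The changes of density add up to at most $2\tau^{-1/10}$, and the errors to at most $2C\tau^{-1/2}$. Together with the same argument for part (b), and after enlarging $C$, this gives for all $T\ge\tau^2$
\[
v_\tau(\rho+2\tau^{-1/10})-C\tau^{-1/2}\le v_T(\rho)\le v_\tau(\rho-2\tau^{-1/10})+C\tau^{-1/2}.
\]
Take the $\limsup$ in $T$ and shift $\rho$ by $\pm2\tau^{-1/10}$.
\end{proof}

\subsection{Proof of the upper bound on the fluctuation exponent}

We now replace the crude $\Delta$ by the fluctuation bound that we are proving, and show that this bound improves itself.

\begin{proof}[Proof of Theorem \ref{t2}\,(i)]
Write $c_*=c(\rho_*)$. Since $\chi\le1$, we may assume $\kappa(\rho_*)>0$. Fix $0<k<\kappa(\rho_*)$, so that
\begin{equation}\label{holder}
|v(\rho)-c_*|\le C|\rho-\rho_*|^k\qquad\text{for all }\rho\in(0,1).
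\end{equation}
At $\rho=\rho_*$ this follows from the monotonicity of $v$.

Write $A\prec B$ if $A\le t^\delta B$ w.h.p. for every $\delta>0$. Consider the statement
\begin{equation}\tag{$H_a$}
|X_t-c_*t|\prec t^a+t|\rho-\rho_*|^k\quad\text{under }\PP_\rho,
\end{equation}
uniformly for $\rho$ in compact subsets of $(0,1)$. The statement $(H_1)$ is true. By the definition of $\prec$, there is a least $a\ge0$ for which $(H_a)$ is true. Suppose, for a contradiction, that this least value satisfies
\begin{equation}\label{contra}
a>\max\{\tfrac12,\,1-\tfrac{k}{2z}\}.
\end{equation}
Let $b\in(0,1/6)$ be a small constant, chosen at the end, and put
\[
n=\lfloor t^b\rfloor,\quad \ell=t/n,\quad s=t^{1-3b},\quad \tau=\ell-s,\quad \eps=s^{-1/(2z)+b},\quad u=|\rho-\rho_*|+\eps .
\]
At every density within $2\eps$ of $\rho$, the statement $(H_a)$ gives
\begin{equation}\label{apriori}
|X_s-c_*s|\prec s^a+su^k,\qquad |X_\tau-c_*\tau|\prec\tau^a+\tau u^k.
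\end{equation}
Fix $\delta\in(0,1)$. By the first bound, Lemma \ref{l:block} applies at these densities with integers $\Delta^+$ in part (a) and $\Delta^-$ in part (b) that satisfy
\begin{equation}\label{delta}
|\Delta^\pm-c_*s|\le2t^\delta(s^a+su^k).
\end{equation}

We first bound the mean displacement in one block at density $\rho-\eps$. Apply Lemma \ref{l:block}(b) to the walk at density $\rho-2\eps$, with $\rho'=\rho-\eps$ and with $\lceil t^{10}\rceil$ blocks. Writing $T=\lceil t^{10}\rceil\ell$, we obtain
\[
m_\tau(\rho-\eps)\le\ell\,v_T(\rho-2\eps)-\Delta^-+1.
\]
Since $2T^{-1/10}\le\eps$, the bounds \eqref{sandwich} and \eqref{holder} give
\[
v_T(\rho-2\eps)\le v(\rho-3\eps)+Ct^{-5}\le c_*+Cu^k+Ct^{-5}.
\]
Combining these with \eqref{delta},
\begin{equation}\label{mean}
m_\tau(\rho-\eps)-c_*\tau\le Ct^\delta(s^a+\tau u^k).
\end{equation}

Next apply Lemma \ref{l:block}(a) to the walk at density $\rho$, with $\rho'=\rho-\eps$ and with $n$ blocks. With high probability,
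\begin{equation}\label{decomp}
X_t-c_*t\le n(\Delta^+-c_*s)+n\left(m_\tau(\rho-\eps)-c_*\tau\right)+\sum_{j=1}^n\left(Z_j-\EE Z_j\right).
\end{equation}
Truncate each $Z_j-c_*\tau$ at the level $t^\delta(\tau^a+\tau u^k)$. By \eqref{apriori}, w.h.p. this changes none of the variables. By the Poisson bound, it changes their means by $o(1/n)$. Hoeffding's inequality then bounds the last sum in \eqref{decomp} by $t^{2\delta}\sqrt n\,(\tau^a+\tau u^k)$ w.h.p.

Insert this bound, \eqref{delta} and \eqref{mean} into \eqref{decomp}. The same argument with (a) and (b) exchanged, at the densities $\rho+\eps$ and $\rho+2\eps$, bounds $c_*t-X_t$. Since $\delta$ is arbitrary,
\[
|X_t-c_*t|\prec ns^a+\sqrt n\,\tau^a+t\eps^k+t|\rho-\rho_*|^k .
\]
The first three terms are at most constant multiples of $t$ raised to the powers
\[
a-b(3a-1),\qquad a-b(a-\tfrac12),\qquad 1-k(1-3b)(\tfrac1{2z}-b).
\]
By \eqref{contra}, all three are less than $a$ when $b$ is small. The choice of $b$ does not depend on the compact set of densities. So $(H_{a'})$ holds for some $a'<a$, a contradiction.

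Hence $(H_a)$ holds with $a=\max\{1/2,1-k/(2z)\}$. Take $\rho=\rho_*$ and let $k\uparrow\kappa(\rho_*)$.
\end{proof}

\subsection{Proof of the lower bound on the H\"older exponent}\label{s:converse}

\begin{proof}[Proof of Theorem \ref{t2}\,(ii)]
Let $a=\chi(\rho_*)\le1/z$ and $c_*=c(\rho_*)$, and fix a small $\gamma>0$. For large $\tau$, put $N=\lfloor\tau^{1/z+2\gamma}\rfloor$, and let $|\rho-\rho_*|\le N^{-1/2}$. Define the event
\[
B=\Big\{\sup_{t\le\tau}|X_t-c_*t|>\tau^{a+\gamma}\Big\}.
\]
Let $\hat B$ be the same event for the walk driven by the truncated environment $\hat\eta$ of Lemma \ref{l:local}. On the event of that lemma, the two walks agree until they leave the tube defining $B$, because $\tau^{a+\gamma}=o(N)$. So $B$ and $\hat B$ coincide w.h.p., both under $\PP_\rho$ and under $\PP_{\rho_*}$.

The event $\hat B$ depends on $\eta(0)$ only through the $2N$ sites of $(-N,N]$. On these sites, the density of $\mu_\rho$ with respect to $\mu_{\rho_*}$ has second moment
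\[
\Big(1+\frac{(\rho-\rho_*)^2}{\rho_*(1-\rho_*)}\Big)^{2N}\le C .
\]
Therefore $\PP_\rho(\hat B)\le C\,\PP_{\rho_*}(\hat B)^{1/2}$. By \eqref{sup}, $B^c$ holds w.h.p. under $\PP_{\rho_*}$. Hence it holds w.h.p. under $\PP_\rho$, uniformly in $\rho$.

Let $T=\lceil\tau^9\rceil\tau$. Restarting at the multiples of $\tau$ gives $|X_T-c_*T|\le T\tau^{a-1+\gamma}$ w.h.p. under $\PP_\rho$. Thus
\[
|v_T(\rho)-c_*|\le2\tau^{a-1+\gamma}\qquad\text{whenever }|\rho-\rho_*|\le N^{-1/2}.
\]
Since $2T^{-1/10}\le\frac12N^{-1/2}$, the bound \eqref{sandwich} at time $T$ gives
\[
|v(\rho)-c_*|\le3\tau^{a-1+\gamma}\qquad\text{whenever }|\rho-\rho_*|\le\tfrac12N^{-1/2}.
\]
Given $\rho\ne\rho_*$ close to $\rho_*$, choose $\tau$ so that $|\rho-\rho_*|=\frac12\tau^{-1/(2z)-\gamma}$. This shows that $\kappa(\rho_*)\ge(1-a-\gamma)/(\frac1{2z}+\gamma)$. Let $\gamma\downarrow0$.
\end{proof}

\subsection{Choice of the density and proof of the main theorem}

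\begin{proof}[Proof of Theorem \ref{t3}]
The mean $m_t$ is the time integral of the expected value of $r_+-r_-$ seen from the walk. So $v_\bullet\le v\le v_\circ$. If $v_\circ<1$, then $v-c<0$ near $0$. If $v_\bullet>-1$, then $v-c>0$ near $1$. Under both conditions, the continuous function $W$ attains its minimum over $[0,1]$ in the interior.

Now let $\rho_*\in(0,1)$ be any local minimum, and put $f(y)=v(\rho_*+y)-c(\rho_*)$. The function $f$ is nonincreasing, and $(v-c)(\rho_*+y)=f(y)+2y$. For small $u>0$, the inequalities $W(\rho_*\pm2u)\ge W(\rho_*)$ read
\begin{equation}\label{min}
\int_0^{2u}f(y)\dd y\ge-4u^2,\qquad\int_{-2u}^0f(y)\dd y\le4u^2 .
\end{equation}
Dividing by $u$ and letting $u\downarrow0$ gives $f(0+)\ge0\ge f(0-)$. By monotonicity, $f(0-)=f(0)=f(0+)=0$. So $f\le0$ to the right of $0$ and $f\ge0$ to the left. The first integral in \eqref{min} is then at most $uf(u)$, and the second is at least $uf(-u)$. We conclude that $-4u\le f(u)\le0\le f(-u)\le4u$, which is \eqref{lip}.
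\end{proof}

\begin{proof}[Proof of Theorem \ref{t1} and of the corollaries]
Let $\rho_*$ be a local minimum of $W$. By \eqref{lip}, $\kappa(\rho_*)\ge1$. Theorem \ref{t2}(i) with $z=3/2$ gives $\chi(\rho_*)\le2/3$. Theorem \ref{t1} now follows from \eqref{sup}, the Borel--Cantelli lemma and the Poisson bound.

Since $\chi(\rho_*)\le1/z$, Theorem \ref{t2}(ii) also applies, and it gives $\chi(\rho_*)\ge1-\kappa(\rho_*)/3$. This proves the formula in Corollary \ref{c1}. On an open interval where $v=c$, every point is a local minimum of $W$ and has $\kappa=1$. Corollary \ref{c2} is Theorem \ref{t2} with $z=2$.
\end{proof}

\section{Technical lemmas}\label{s:tech}

We use the graphical constructions: a rate one clock at each site for the TASEP, and a rate one stirring clock on each edge for the SSEP. Both have a finite speed of propagation. That is, for a suitable constant $C_0$, the probability that a chain of adjacent rings carries information from a given site over a distance $r\ge C_0t$ within time $t$ is at most $Ce^{-r}$.

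For the TASEP, define a height function by $h_0(0)=0$ and $h_t(x)-h_t(x-1)=\eta_x(t)$, where a jump from $x$ to $x+1$ lowers $h(x)$ by one. When the clock at $x$ rings, $h(x)$ is replaced by $\max\{h(x-1),h(x+1)-1\}$.

A \emph{backward path} $\pi$ from $(x,t)$ runs down in time, and steps to one of the two neighbours whenever it meets a ring at its current site. Let $R(\pi)$ be its number of steps to the right. Iterating the update rule gives
\begin{equation}\label{var}
h_t(x)=\max_\pi\left[h_0(\pi(0))-R(\pi)\right].
\end{equation}
A \emph{root} of $(x,t)$ is the endpoint $\pi(0)$ of a maximizing path.

Let $G_t(y,\cdot)$ be the height function started from $G_0(y,x)=\min\{x-y,0\}$, with the same clocks. Thus $-G_t(y,x)$ counts the particles to the right of $x$ at time $t$, when initially the sites up to $y$ are full and the others are empty. Since $h_0\ge h_0(y)+G_0(y,\cdot)$, formula \eqref{var} gives
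\begin{equation}\label{env}
h_t(x)\ge h_0(y)+G_t(y,x)\quad\text{for all }y,\text{ with equality if $y$ is a root of $(x,t)$.}
\end{equation}
The only input from exact formulas is the following standard estimate.

\begin{lemma}[\cite{fn}, Appendix B; see also \cite{bfp}]\label{l:step}
For every $\alpha_0<1$ there are $C,C'>0$ with the following property. For all large $t$, all $u\ge0$, and all $x,y$ such that $\alpha=(x-y)/t\in[-\alpha_0,\alpha_0]$,
\[
\PP\left(\left|G_t(y,x)+\tfrac t4(1-\alpha)^2\right|\ge ut^{1/3}\right)\le Ce^{-u/C'} .
\]
\end{lemma}

\begin{lemma}\label{l:roots}
Let $\gamma>0$. For the TASEP started from $\mu_\rho$, w.h.p. every root of $(x,t)$ is within $t^{2/3+\gamma}$ of $x-c(\rho)t$, uniformly in $x$.
\end{lemma}

\begin{proof}
We may assume $\gamma<1/2$ and $\rho\in[2\delta,1-2\delta]$. Put $\alpha_0=1-\delta$ and $y_0=\lfloor x-c(\rho)t\rfloor$. For $y\in\ZZ$ write $k=|y-y_0|$ and $\alpha=(x-y)/t$. By \eqref{env}, a root $y$ satisfies $F(y)\ge0$, where
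\[
F(y)=h_0(y)-h_0(y_0)+G_t(y,x)-G_t(y_0,x).
\]
We show that w.h.p. $F(y)<0$ for all $y$ with $k\ge\frac12t^{2/3+\gamma}$.

By Hoeffding's inequality, w.h.p. $|h_0(y)-h_0(y_0)-\rho(y-y_0)|\le k^{(1+\gamma)/2}$ for all such $y$. By Lemma \ref{l:step}, w.h.p. $|G_t(y,x)+\frac t4(1-\alpha)^2|\le t^{1/3+\gamma}$ for all $y$ with $|\alpha|\le\alpha_0$, and this includes $y_0$. We work on these events, and use the identity
\[
-\rho\alpha-\tfrac14(1-\alpha)^2=-\rho(1-\rho)-\tfrac14(\alpha-c(\rho))^2 .
\]
If $|\alpha|\le\alpha_0$, it gives
\[
F(y)\le-\frac{(k-1)^2}{4t}+k^{(1+\gamma)/2}+3t^{1/3+\gamma}<0
\]
for large $t$.

If $|\alpha|>\alpha_0$, we use $G_t(y,x)\le\min\{x-y,0\}$ instead. Then $\rho(y-x)+G_t(y,x)+\rho(1-\rho)t$ is at most $-\rho(\alpha-1+\rho)t$ when $\alpha>0$, and at most $-(1-\rho)(|\alpha|-\rho)t$ when $\alpha<0$. Both are at most $-\delta'k$ for some $\delta'=\delta'(\delta)>0$. Since $k\ge\delta t$ in this case,
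\[
F(y)\le-\delta'k+k^{(1+\gamma)/2}+2t^{1/3+\gamma}<0.\qedhere
\]
\end{proof}

\begin{lemma}[Sprinkling]\label{l:sprinkle}
Fix $\gamma,K>0$. Let $\eta(0)\sim\mu_\rho$ and $\eta'(0)\sim\mu_{\rho'}$ be independent, with $\rho'-\rho\ge s^{-1/(2z)+\gamma}$. There is a coupling under which, given both initial configurations, $\eta$ and $\eta'$ are each an exclusion process started from its own configuration, and w.h.p. as $s\to\infty$,
\[
\eta_x(t)\le\eta'_x(t)\qquad\text{for all }|x|\le s^K\text{ and }t\in[s,s^K].
\]
\end{lemma}

\begin{proof}
We may assume $K\ge1$ and $\gamma<1/4$.

\emph{TASEP.} Use the same clocks for both processes. Let $\pi$ be a maximizing path for $h_s(x)$, and let $\pi'$ be a maximizing path for $h'_s(x-1)$. We have $(c(\rho)-c(\rho'))s\ge2s^{2/3+\gamma}$. So by Lemma \ref{l:roots} with $\gamma/2$, w.h.p. $\pi(0)<\pi'(0)$ for all $|x|\le s^{K+1}$.

At time $s$ the two paths are in the opposite order. They make unit steps and never step at the same time from different sites, so they meet. Exchange their parts below a meeting point. This produces a path from $(x-1,s)$ to $\pi(0)$ and a path from $(x,s)$ to $\pi'(0)$, with the same total number of right steps as before. By \eqref{var},
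\[
h_s(x-1)+h'_s(x)\ge h_s(x)+h'_s(x-1),
\]
which says that $\eta_x(s)\le\eta'_x(s)$. Common clocks preserve this order. By the finite speed of propagation, w.h.p. the sites outside $[-s^{K+1},s^{K+1}]$ do not affect $[-s^K,s^K]$ before time $s^K$.

\emph{SSEP.} We use the coupling of \cite{bt}, following particles by their stirring labels. Divide $\ZZ$ into intervals of length $b=\lfloor s^{1/2-\gamma}\rfloor$, and divide time into rounds of length $b^2$. Call an interval good if it contains at least as many $\eta'$-particles as $\eta$-particles.

At the start of each round, in each good interval, pair every unjoined $\eta$-particle with a distinct unjoined $\eta'$-particle of that interval. A pair becomes \emph{joined} when its two particles are at the same site. The two processes use a common clock on the edges adjacent to a joined pair, and independent clocks on all other edges. Each marginal is then a stirring process, and joined pairs stay together forever.

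The two particles of an unjoined pair never jump at the same time. Indeed, this would require a common clock on the edge between them, and neither endpoint of that edge holds a joined pair. So they move as independent simple random walks until they meet. They start within distance $b$, so they meet during the round with conditional probability at least some constant $p>0$.

Both marginals are stationary. By Hoeffding's inequality, a given interval fails to be good at the start of a given round with probability at most
\[
2\exp\left(-b(\rho'-\rho)^2/2\right)\le2\exp(-s^\gamma/4).
\]
There are at least $s^{2\gamma}/2$ complete rounds before time $s$. By a union bound and the finite speed of propagation, w.h.p. every $\eta$-particle that starts in $[-s^{K+1},s^{K+1}]$ is joined by time $s$. With high probability, no other $\eta$-particle enters $[-s^K,s^K]$ before time $s^K$.
\end{proof}

\begin{lemma}[Locality]\label{l:local}
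Fix $\gamma>0$ and $\rho_*\in(0,1)$, and put $N=\lfloor\tau^{1/z+2\gamma}\rfloor$. Let $\hat\eta(0)$ equal $1$ on $(-\infty,-N]$, equal $\eta(0)$ on $(-N,N]$, and equal $0$ on $(N,\infty)$. Run $\hat\eta$ with the same clocks as $\eta$. Uniformly in $|\rho-\rho_*|\le N^{-1/2}$, w.h.p. under $\PP_\rho$ as $\tau\to\infty$,
\[
\hat\eta_x(t)=\eta_x(t)\qquad\text{for all }t\le\tau\text{ and }|x-c(\rho_*)t|\le N/2 .
\]
\end{lemma}

\begin{proof}
By the finite speed of propagation, it is enough to prove equality at integer times $t\le\tau$, for $|x-c(\rho_*)t|\le2N/3$.

For the SSEP, both $\eta_x(t)$ and $\hat\eta_x(t)$ are the initial values at the endpoint of a simple random walk run for time $t$ from $x$. With high probability all these endpoints lie in $(-N,N]$.

For the TASEP, $\hat h_0\le h_0$ everywhere, with equality on $[-N,N]$. By \eqref{var}, $\hat h_t(x)=h_t(x)$ whenever $(x,t)$ has a root for $h$ in $[-N,N]$. We claim that w.h.p. this is the case for all integer $t\le\tau$ and all $|x-c(\rho_*)t|\le3N/4$. For $t\le\tau^{1/2}$ it follows from the finite speed of propagation. For larger $t$ it follows from Lemma \ref{l:roots}, because
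\[
|c(\rho)-c(\rho_*)|\,t+t^{2/3+\gamma}\le2\tau N^{-1/2}+\tau^{2/3+\gamma}=o(N).\qedhere
\]
\end{proof}

\end{document}
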